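\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\newtheorem*{mconj}{Martin's Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\res}{{\upharpoonright}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ledec}{\leq_{\mathrm{dec}}}
\newcommand{\nledec}{\not\leq_{\mathrm{dec}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Dm}{\Diamond}

\title[Decomposing Arbitrary Functions]{Decomposing Arbitrary Functions and Martin's Conjecture for Order-Preserving Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Slaman and Steel proved the second part of Martin's conjecture for order-preserving Borel functions, and Lutz and Siskind proved the first part for all order-preserving functions.
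We prove the second part for all order-preserving functions, which completes the order-preserving case of the conjecture.
It follows from a decomposition theorem that assumes no invariance.
Under the axiom of determinacy, for any two functions $F$ and $G$ on Baire space, either $F$ splits into countably many pieces that are continuously Weihrauch reducible to $G$, or the jump of $G$ splits into countably many pieces that are reducible to $F$.
Piecewise reducibility is a prewellordering, and a Solecki-type dichotomy holds at every jump operator.
The proof iterates a variant of Kumabe-Slaman forcing along the reversed order of the natural numbers.
\end{abstract}

\maketitle

\section{Summary}
\subsection{Introduction}

The theory of countable decompositions grew out of Luzin's question whether Borel functions are always countable unions of continuous ones.
They are not, and there is essentially one obstruction: a Borel function with no such decomposition contains a copy of the Turing jump.
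This is the Solecki dichotomy \cite{Sol,Zap,PS}.
Kihara \cite{Kih} treated decomposability at all Borel levels by translating it into inequalities between Turing degrees and applying the Shore-Slaman join theorem \cite{ShSl}; see also Gregoriades-Kihara-Ng \cite{GKN}.
Lutz \cite{Lutz} later showed that join theorems and weak forms of the Solecki dichotomy are nearly equivalent, level by level.
Thus, up to countable decomposition, a Borel function is measured by a number of Turing jumps.
\emph{Is there such a well-ordered scale for all definable functions?}

For degree-invariant functions, this question is a well-known problem of Martin.
A function $f:2^\omega\to2^\omega$ is \emph{invariant} if $x\equiv_Ty$ implies $f(x)\equiv_Tf(y)$, and \emph{order-preserving} if $x\leq_Ty$ implies $f(x)\leq_Tf(y)$.
Write $f\leq_Mg$ if $f(x)\leq_Tg(x)$ on a Turing cone, and write $f'$ for $x\mapsto f(x)'$.

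\begin{mconj}
Assume $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$.
\begin{enumerate}
\item Every invariant $f$ has constant degree on a cone or satisfies $\id\leq_Mf$.
\item The invariant functions $f\geq_M\id$ are prewellordered by $\leq_M$, and the successor of $f$ is $f'$.
\end{enumerate}
\end{mconj}

See \cite{MSS} for a survey.
Steel \cite{St} and Slaman-Steel \cite{SlSt} proved the conjecture for uniformly invariant functions.
For order-preserving functions, Lutz and Siskind \cite{LS} proved part (1), while part (2) has been known since 1988 for Borel functions \cite{SlSt}.
The Borel argument depends on knowing the iterated jumps in advance and on a join theorem for each of them.
A join theorem for the hyperjump is due to Woodin (see \cite{JS}).
Lutz and Siskind have reported progress above the hyperjump by means of mouse operators \cite{LutzTalk,SisTalk}.
To our knowledge, the general order-preserving case has remained open.

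In this paper, we prove part (2) for all order-preserving functions.
In fact, we answer the question above for arbitrary functions: they are prewellordered by piecewise continuous Weihrauch reducibility.
The closest result of this kind that we know beyond the Borel functions is due to Kihara \cite{Kih2}.
Using Becker's analysis of uniform jump operators \cite{Beck}, he showed that the \emph{parallelized} continuous Weihrauch degrees of real-valued functions are well-ordered.
Parallelization supplies uniformity, which is what is missing in our setting.

We make no attempt to identify the levels of the hierarchy, and we use no inner model theory beyond ordinal definability.
We build an artificial jump hierarchy, inserting arbitrary constants along the way, until it bounds the given function.
A generic extension then raises each old real to the least level that computes it.
The difficulty is that the function may take a more complicated value at the extension.
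To prevent this, we construct a descending sequence of reals, each of which behaves as a generic extension of the next.

Several ingredients are borrowed.
Stems with finitely many restraints, and their analysis by compactness and cone avoidance, come from Kumabe-Slaman forcing \cite{ShSl}.
Coding along all ground reals at once is in the spirit of almost disjoint coding \cite{JenSol}.
Applying a join theorem to order-preserving functions is the idea of \cite{SlSt}, and applying it to decompositions is the idea of \cite{Kih}.
Ill-founded iterations of other forcings have been studied before; see, for instance, \cite{Kan}.

\subsection{Preliminaries}

We work in $\mathsf{ZF}+\mathsf{DC}+\mathsf{AD}$ throughout.
A \emph{real} is an element of $\omega^\omega$, and subsets of $\omega$ are identified with elements of $2^\omega$.
We write $\Phi_e$ for the $e$-th Turing functional, and $W_e$ for the $e$-th computably enumerable set of finite subsets of $\omega$.
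A \emph{cone} is a set $\{x:x\geq_Tc\}$, and a set is \emph{cofinal} if it meets every cone.
The phrase ``uniformly in $x$'' means that one algorithm works for all $x$.
A $\Pi^0_1$ class is lightface unless an oracle is displayed.

We use the following standard consequences of determinacy.
\begin{enumerate}
\item[(D1)] Every subset of a Polish space has the Baire property and the perfect set property.
\item[(D2)] Every well-orderable set of reals is countable.
\item[(D3)] (Martin \cite{Mar}; see \cite{MSS,LS}.) Every cofinal set closed under $\equiv_T$ contains a cone. If $\bigcup_nA_n\subseteq2^\omega$ is cofinal, then some $A_n$ contains all paths of a perfect tree $S$ which is \emph{pointed}, that is, computable from each of its paths.
\end{enumerate}
We also need two classical theorems.
\begin{enumerate}
\item[(C1)] (Cone avoidance \cite{JoSo}.) Let $A$ be a finite set of reals, none computable from $c$. Every nonempty $\Pi^0_1(c)$ subset of $(2^\omega)^k$ has a member that computes no element of $A$.
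\item[(C2)] (Mittag-Leffler theorem \cite[II.3.5]{Bou}.) Let $Y_0\supseteq Y_1\supseteq\cdots$ be Polish spaces, each with its own topology. If each inclusion $Y_{n+1}\to Y_n$ is continuous with dense range, then $\bigcap_nY_n$ is dense in $Y_0$.
\end{enumerate}

\begin{defin}
Let $F$ and $G$ be partial functions from $\omega^\omega$ to $\omega^\omega$.
\begin{enumerate}
\item $F$ is \emph{continuously Weihrauch reducible} to $G$ ($F\leq_WG$) if there are partial continuous functions $h,k$ with $F(u)=k(u\oplus G(h(u)))$ for all $u\in\dom F$.
\item $F\ledec G$ if $\dom F$ has a countable partition $\{Q_i\}_{i\in\omega}$ with $F\res Q_i\leq_WG$ for every $i$.
\item The \emph{jump} of $G$ is given by $G^+(u\oplus v)=(G(u)\oplus u\oplus v)'$, for $u\in\dom G$ and $v\in\omega^\omega$.
\end{enumerate}
\end{defin}

Clearly $G\leq_WG^+$.
The relation $F\ledec\id$ says that $F$ is decomposable into countably many continuous functions.
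If $G$ is the $n$-th Turing jump, then $F\ledec G$ says that $F$ is decomposable into countably many $\mathbf{\Sigma}^0_{n+1}$-measurable functions.

\subsection{Main Theorem}

\begin{thm}\label{thm:martin}
The order-preserving functions $f\geq_M\id$ are prewellordered by $\leq_M$, and the successor of $f$ is $f'$.
\end{thm}

Together with \cite{LS}, this gives both parts of Martin's conjecture for order-preserving functions.
In $\mathsf{ZFC}$, it applies to all functions in $L(\mathbb R)$ whenever $L(\mathbb R)\models\mathsf{AD}$.
Theorem \ref{thm:martin} is a special case of the following.

\begin{thm}\label{thm:dec}
For all partial functions $F$ and $G$ on $\omega^\omega$,
\[F\ledec G\quad\text{or}\quad G^+\ledec F.\]
Moreover, $\ledec$ prewellorders the partial functions on $\omega^\omega$.
\end{thm}

Call $J:\omega^\omega\to\omega^\omega$ a \emph{jump operator} if $x\leq_TJ(x)$ for all $x$, and there is $h:\omega\to\omega$ such that $y=\Phi_e(x)$ implies $J(y)=\Phi_{h(e)}(J(x))$.
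Examples are the identity, the iterated Turing jumps, the hyperjump, the complete $\Sigma^1_n(x)$ sets, and the sharp.

\begin{thm}\label{thm:sol}
Let $J$ be a jump operator and $F$ a partial function on $\omega^\omega$.
Exactly one of $F\ledec J$ and $J'\leq_WF$ holds.
\end{thm}

For the iterated Turing jumps, this is the weak Solecki dichotomy studied in \cite{Lutz}.
Section \ref{sec:more} contains two further consequences: a general join theorem on a cone, and a version of Theorem \ref{thm:martin} for the arithmetic degrees.

\section{Proof of Main Theorem}
\subsection{Decompositions versus Degrees}

Write $F\leq_xG$ if for every $u\leq_Tx$ in $\dom F$ there is $v\leq_Tx$ in $\dom G$ such that $F(u)\leq_TG(v)\oplus x$.
This relation is transitive and depends only on the degree of $x$.
The next lemma adapts the translation used in \cite{Kih}.

\begin{lem}\label{lem:trans}
$F\ledec G$ if and only if $F\leq_xG$ for all $x$ in some cone.
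\end{lem}

\begin{proof}
For the forward direction, take the cone above an oracle that computes the countably many continuous functions involved.
Conversely, let $c$ be a base of the cone.
The sets
\[\{u\in\dom F:F(u)=\Phi_i(G(\Phi_e(u\oplus c))\oplus u\oplus c)\}\qquad(e,i\in\omega)\]
cover $\dom F$, and the restriction of $F$ to each of them is $\leq_WG$.
\end{proof}

All our results follow from one statement about Turing degrees.

\begin{thm}\label{thm:key}
Let $\{F_n\}_{n\in\omega}$ be partial functions on $\omega^\omega$, and let $c$ be a real.
There are $x\geq_Tc$, a countable limit ordinal $\delta$, and a $\leq_T$-increasing sequence $(w_\xi)_{\xi<\delta}$ with $w_0\equiv_Tx$ and $w_{\xi+1}\equiv_Tw_\xi'$, having the following property.
For every $n$ and every $u\leq_Tx$ in $\dom F_n$, there are $\xi<\delta$ and $v\leq_Tx$ in $\dom F_n$ such that
\[F_n(u)\leq_Tw_\xi\equiv_TF_n(v)\oplus x.\]
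\end{thm}

We prove it in Sections \ref{sec:forcing}--\ref{sec:analysis}.
First, we derive the main theorems.

\begin{proof}[Proof of Theorem \ref{thm:dec}]
Let $x$ and $(w_\xi)$ be given by Theorem \ref{thm:key} for a list containing $F$ and $G$.
Let $\Lambda(F)$ be the set of $\xi$ such that $w_\xi\equiv_TF(v)\oplus x$ for some $v\leq_Tx$, and put $\mathrm{rk}(F)=\sup\{\xi+1:\xi\in\Lambda(F)\}$.
If $\mathrm{rk}(F)\leq\mathrm{rk}(G)$, then $F\leq_xG$.
Otherwise, some $\xi\in\Lambda(F)$ exceeds every member of $\Lambda(G)$.
Then $(G(u)\oplus x)'\leq_Tw_\xi$ for all $u\leq_Tx$ in $\dom G$, so $G^+\leq_xF$.

Suppose that $F\nledec G$.
By (D3) and Lemma \ref{lem:trans}, $F\leq_xG$ fails on a cone.
Since $c$ is arbitrary, $G^+\leq_xF$ holds cofinally, and hence on a cone.
Thus $G^+\ledec F$, and in particular $G\ledec F$.

Finally, suppose that $F_n\nledec F_{n+1}$ for all $n$.
Choose $c$ such that $F_n\leq_xF_{n+1}$ fails for all $n$ and all $x\geq_Tc$.
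Theorem \ref{thm:key} then gives $\mathrm{rk}(F_0)>\mathrm{rk}(F_1)>\cdots$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:martin}]
Let $f,g\geq_M\id$ be order-preserving.
On a cone, $f\leq_xg$ is equivalent to $f(x)\leq_Tg(x)$, and $g^+\leq_xf$ is equivalent to $g(x)'\leq_Tf(x)$.
So $\leq_M$ agrees with $\ledec$ on these functions, and $f\not\leq_Mg$ implies $g'\leq_Mf$.
Since $g'$ is order-preserving and $g<_Mg'$, it is the successor of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
If both alternatives held, Lemma \ref{lem:trans} would give $J(x)'\leq_TJ(x)$ on a cone.
Suppose that $F\nledec J$, so that $J^+\ledec F$.
By Lemma \ref{lem:trans} and (D3), there are $e,i$ and a pointed perfect tree $S$ such that
\[J(x)'=\Phi_i(F(\Phi_e(x))\oplus x)\quad\text{for all }x\in[S].\]
We may assume that the paths compute $S$ uniformly.
Indeed, some set $\{x\in[S]:\Phi_j(x)=S\}$ is somewhere dense in $[S]$, and an $S$-computable search gives a perfect subtree whose paths all lie in this set.

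There is now a continuous $\pi:\omega^\omega\to[S]$ such that $\pi(u)$ computes $u$ uniformly: code the graph of $u$ at the splitting nodes.
Then $J(\pi(u))$ computes $J(u)$ uniformly, so $J(\pi(u))'$ computes $J(u)'$ uniformly.
The displayed equation yields $J'\leq_WF$.
\end{proof}

\subsection{Hierarchies and Forcing}\label{sec:forcing}

Let $Z$ be the space of \emph{labelings} $z:2^{<\omega}\to\omega$.
Let $X=Z^\omega$, which we identify computably with $\omega^\omega$, and let $s:X\to X$ be the shift.
We write $x=(z,y)$ when $z=x(0)$ and $y=sx$.

An \emph{atom} is either a triple $(n,\rho,i)\in\omega\times2^{<\omega}\times\omega$, or a symbol $N(\eta,e)$ with $\eta<\omega_1$ and $e\in\omega$.
A \emph{formula} is a finite set of atoms, read as a conjunction.
Let $L_\xi$ be the set of formulas in which $N(\eta,e)$ occurs only for $\eta<\xi$.
Let $\top$ be the empty formula, and let $\bot=\{(0,\emptyset,0),(0,\emptyset,1)\}$.

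\begin{defin}
A \emph{hierarchy} of length $\delta<\omega_1$ is a sequence $\nu=(\nu_\xi)_{\xi<\delta}$ of surjections $\nu_\xi:\omega\to L_\xi$ with $\nu_\xi(0)=\top$.
For finite $D\subseteq\omega$, let $\nu_\xi(D)$ be the conjunction of the $\nu_\xi(i)$ with $i\in D$.
Satisfaction for $L_\delta$ is defined by recursion:
\begin{align*}
x\models(n,\rho,i)&\iff x(n)(\rho)=i,\\
x\models N(\xi,e)&\iff\text{there is no $D\in W_e$ with }x\models\nu_\xi(D).
\end{align*}
Put $[\varphi]=\{x:x\models\varphi\}$ and $T_\xi(x)=\{i:x\models\nu_\xi(i)\}$.
The \emph{level} of a real $a$ over $y\in X$ is the least $\xi<\delta$ with $a\leq_TT_\xi(y)$, and is $\infty$ if there is none.
\end{defin}

For $\xi\leq\delta$, let $\tau_\xi$ be the topology with basis $\{[\varphi]:\varphi\in L_\xi\}$.
Then $\tau_0$ is the usual topology, and $[\varphi]$ is $\tau_\xi$-closed for $\varphi\in L_{\xi+1}$.
Hence every $\tau_\xi$ is Polish \cite[13.2 and 13.3]{Kec}, and $T_\xi$ is $\tau_\xi$-continuous.

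Fix $y\in X$; levels are taken over $y$.
We define a forcing that adds a labeling $z$.
A \emph{stem} is a function $t:2^{<m}\to\omega$, and we put $|t|=m$.
For stems $t\subseteq t^*$ and $b\in2^\omega$, the set of new labels along $b$ is
\[\ell(t,t^*,b)=\{t^*(b\res j):|t|\leq j<|t^*|\}.\]
A \emph{condition over $y$} is a triple $p=(t_p,R_p,K_p)$.
Here $t_p$ is a stem, $R_p$ and $K_p$ are disjoint finite subsets of $2^\omega$, and every member of $K_p$ has level $<\delta$.
Members of $R_p$ are \emph{restraints}, and members of $K_p$ are \emph{keys}.
The intention is that the future labels along a restraint are $0$, while those along a key of level $\xi$ enumerate $T_\xi(z,y)$.
Let $p\res\xi$ be the result of deleting the keys of level $\geq\xi$.

\begin{defin}
We have $q\leq p$ if $t_q\supseteq t_p$, $R_q\supseteq R_p$, $K_q\supseteq K_p$, and
\begin{itemize}
\item $\ell(t_p,t_q,b)\subseteq\{0\}$ for every $b\in R_p$;
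\item $q\Vdash\nu_\eta(\ell(t_p,t_q,a))$ for every $a\in K_p$, where $\eta$ is the level of $a$.
\end{itemize}
A condition forces a formula if it forces each of its atoms, where
\begin{itemize}
\item $p\Vdash(0,\rho,i)$ if $t_p(\rho)$ is defined and equals $i$;
\item $p\Vdash(n+1,\rho,i)$ if $y(n)(\rho)=i$;
\item $p\Vdash N(\xi,e)$ if there are no $q\leq p\res(\xi+1)$ and $D\in W_e$ with $q\Vdash\nu_\xi(D)$.
\end{itemize}
\end{defin}

This recursion is legitimate, since $q\leq p\res(\xi+1)$ refers only to the forcing of formulas in $L_\xi$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item For $\varphi\in L_\xi$, whether $p\Vdash\varphi$ depends only on $p\res\xi$, $y$, and $\nu\res\xi$.
\item If $q\leq p$ and $p\Vdash\varphi$, then $q\Vdash\varphi$.
\item The relation $\leq$ is transitive.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows by induction, because $q$ may be replaced by $q\res(\eta+1)$ in the clause for $N(\eta,e)$.
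Consequently, $q\leq p$ implies $q\res\xi\leq p\res\xi$.

Assume (2) for $L_\xi$.
Suppose that $q^*\leq q\leq p$, and that all keys of $p$ have level $\leq\xi$.
The formulas listed along these keys between $t_p$ and $t_q$ are forced by $q$, and hence by $q^*$.
So $q^*\leq p$.
It follows that, for arbitrary $q\leq p$, every extension of $q\res(\xi+1)$ extends $p\res(\xi+1)$.
This gives (2) for $L_{\xi+1}$.
Once (2) is known in general, the same argument gives (3).
\end{proof}

A \emph{signature} is a pair $\sigma=(t,V)$ consisting of a stem and a clopen set $V\subseteq2^\omega$.
A condition $p$ \emph{has signature} $\sigma$ if $t_p=t$, $K_p\subseteq V$, and $R_p\cap V=\emptyset$.
There are only countably many signatures.
If $p$ and $q$ both have signature $\sigma$, then so does their common extension $(t,R_p\cup R_q,K_p\cup K_q)$.

\subsection{Complexity of the Forcing Relation}

A \emph{name of level $\eta$} is a pair $(\eta,e)$ with $e\in\omega$.
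It is \emph{valid at $y$} if $\Phi_e(T_\eta(y))$ is an element of $2^\omega$ whose level over $y$ is exactly $\eta$.
If $\kappa$ is a finite set of names, all valid at $y$, then $\kappa(y)$ denotes the set of their values.
We identify a tuple of restraints with the set of its entries.

\begin{defin}
A hierarchy is \emph{good at $\xi$} if the following hold.
\begin{enumerate}
\item[(H1)] $\omega\setminus T_\xi(x)$ is enumeration reducible to $T_\xi(x)$, uniformly in $x$.
\item[(H2)] $T_\xi(x)$ computes $x$ and $T_\xi(sx)$, uniformly in $x$. If $\xi>0$, it also uniformly computes $\bigoplus_jT_{\eta_j}(x)'$, for some fixed enumeration $(\eta_j)_{j\in\omega}$ of $\xi$.
\item[(H3)] Let $\varphi\in L_{\xi+1}$, let $t$ be a stem, let $k\in\omega$, and let $\kappa$ be a finite set of names of level $\leq\xi$. There is a $\Pi^0_1$ class $P\subseteq(2^\omega)^{1+k}$ such that, whenever $\kappa$ is valid at $y$ and $\bar b\in(2^\omega\setminus\kappa(y))^k$,
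\[(t,\bar b,\kappa(y))\Vdash\varphi\text{ over }y\iff(T_\xi(y),\bar b)\in P.\]
\end{enumerate}
It is \emph{good} if it is good at every ordinal below its length.
\end{defin}

By Lemma \ref{lem:basic}, goodness at $\xi$ depends only on $\nu\res(\xi+1)$.
In Lemmas \ref{lem:def}--\ref{lem:stable}, we assume that $\xi\leq\delta$ and that the hierarchy is good at every $\eta<\xi$.

\begin{lem}\label{lem:def}
Let $\eta<\xi$.
\begin{enumerate}
\item For every $\Pi^0_1$ class $P$, the set $\{x:T_\eta(x)\in P\}$ is $\tau_{\eta+1}$-clopen.
\item The map $x\mapsto T_\eta(x)'$ is $\tau_\xi$-continuous, and $s$ is continuous from $\tau_\xi$ to $\tau_\xi$.
\item Validity of a given name of level $\eta$ at $y$ is a $\Pi^0_2$ property of $T_\eta(y)$. For a name of level $<\eta$, it is a $\Pi^0_1$ property of $T_\eta(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
By (H1), negative queries to $T_\eta(x)$ can be replaced by searches for positive information.
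So the set in (1) is $[N(\eta,e)]$ for some $e$.
Item (2) follows from (1) and (H2).

For (3), enumerate $\eta$ as in (H2).
The name $(\eta,e)$ is valid if and only if $a=\Phi_e(T_\eta(y))$ belongs to $2^\omega$ and, for all $i,j$, there is $m$ such that $\Phi_i(T_{\eta_j}(y))(m)$ diverges or differs from $a(m)$.
By (H2), this is $\Pi^0_2$ in $T_\eta(y)$.
It is therefore $\Pi^0_1$ in $T_\eta(y)'$.
Applying this at a lower level and using (H2) gives the last assertion.
\end{proof}

For $A\subseteq K_p$, put $p^A=(t_p,R_p\cup A,K_p\setminus A)$.
The next lemma is our version of the compactness argument of \cite{ShSl}.

\begin{lem}[Exchange]\label{lem:exchange}
Let $A\subseteq K_p$.
Suppose that the keys in $A$ have level $\geq\xi$, and the other keys of $p$ have level $\leq\xi$.
If some extension of $p^A$ forces $\varphi\in L_\xi$, then so does some extension of $p$.
\end{lem}

\begin{proof}
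Let $q\leq p^A$ force $\varphi$.
Let $\psi\in L_\xi$ be the conjunction of $\varphi$ and the formulas listed between $t_p$ and $t_q$ along the keys in $K_p\setminus A$.
Then $q\Vdash\psi$.

We claim that some condition $(t_q,R,K_q)$ with $R\cap A=\emptyset$ forces $\psi$.
If $\psi\in L_0$, take $R=\emptyset$.
Otherwise $\psi\in L_{\eta+1}$ for some $\eta<\xi$.
Let $(t_q,V)$ be a signature of $q$, and let $k=|R_q|$.
Apply (H3) at $\eta$, using names for the keys of $q\res(\eta+1)$.
It shows that
\[\{\bar b\in(2^\omega\setminus V)^k:(t_q,\bar b,K_q)\Vdash\psi\}\]
is a nonempty $\Pi^0_1(T_\eta(y))$ class.
No element of $A$ is computable from $T_\eta(y)$, so (C1) gives a member with no entry in $A$.
This proves the claim.

Now $(t_q,R\cup R_p,K_q\cup A)$ is a condition forcing $\psi$.
The new labels along $R_p\cup A$ are all $0$, and $0$ stands for $\top$ at every level.
By the choice of $\psi$, this condition extends $p$.
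\end{proof}

\begin{lem}\label{lem:decide}
Let $\eta<\xi$.
\begin{enumerate}
\item If $p\Vdash\varphi\in L_{\eta+1}$ and $A\subseteq K_p$ consists of keys of level $\eta$, then $p^A\Vdash\varphi$.
\item For each $e$, every condition has an extension forcing either $N(\eta,e)$ or $\nu_\eta(D)$ for some $D\in W_e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For the atoms of $L_\eta$, note that $p^A\res\eta\leq p\res\eta$.
For an atom $N(\eta,e)$, apply Lemma \ref{lem:exchange} at $\eta$ to $p\res(\eta+1)$.

(2) Given $p$, let $A$ be the set of its keys of level $>\eta$.
If $p^A\Vdash N(\eta,e)$, apply Lemma \ref{lem:exchange} at $\eta+1$.
Otherwise, some extension of $p^A=p^A\res(\eta+1)$ forces $\nu_\eta(D)$ with $D\in W_e$, and we apply Lemma \ref{lem:exchange} at $\eta$.
\end{proof}

We next let the ground point $y$ vary.

\begin{lem}[Stability]\label{lem:stable}
Suppose that $q$ forces $\varphi\in L_\xi$ over $y$.
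Let $\kappa$ be a finite set of names of level $<\xi$, valid at $y$, with $\kappa(y)\subseteq K_q$.
There are a clopen set $V$ and a $\tau_\xi$-neighborhood $Y$ of $y$ such that:
\begin{enumerate}
\item $V$ is disjoint from $R_q$, and contains $\kappa(y)$ and all keys of $q$ of level $\geq\xi$;
\item if $y^*\in Y$ and $\kappa$ is valid at $y^*$, then $\varphi$ is forced over $y^*$ by a condition with signature $(t_q,V)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\varphi\in L_0$, take any signature $(t_q,V)$ of $q$.
The condition $(t_q,\emptyset,\emptyset)$ forces $\varphi$ over all points near $y$.

Otherwise $\varphi\in L_{\eta+1}$ for some $\eta<\xi$.
Let $A$ be the set of keys of $q$ of level $\eta$ that are not in $\kappa(y)$.
By Lemma \ref{lem:decide}, $q^*=q^A\res(\eta+1)$ forces $\varphi$.
Let $(t_q,V)$ be a signature of $q^A$; then (1) holds.
Choose a finite set $\lambda$ of names valid at $y$ such that $\lambda(y)=K_{q^*}$ and all names in $\lambda\setminus\kappa$ have level $<\eta$.
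Let $P$ be given by (H3) at $\eta$ for $\varphi$, $t_q$, $k=|R_{q^*}|$, and $\lambda$.
Let $Y$ consist of all $y^*$ such that:
\begin{itemize}
\item every name in $\lambda\setminus\kappa$ is valid at $y^*$;
\item for each $(\zeta,e)\in\lambda$, the computation $\Phi_e(T_\zeta(y^*))$ produces a finite binary string whose cylinder is contained in $V$;
\item $(T_\eta(y^*),\bar b)\in P$ for some $\bar b\in(2^\omega\setminus V)^k$.
\end{itemize}
The second requirement is $\tau_\eta$-open.
The first and third are $\Pi^0_1$ in $T_\eta(y^*)$, by Lemma \ref{lem:def}(3) and compactness, respectively.
Thus $Y$ is a $\tau_{\eta+1}$-open set containing $y$.
If $y^*\in Y$ and $\kappa$ is valid at $y^*$, then $(t_q,\bar b,\lambda(y^*))$ witnesses (2).
\end{proof}

Goodness can be maintained while inserting any sufficiently powerful constant.

\begin{lem}[Extension]\label{lem:extend}
Let $\nu$ be a good hierarchy of length $\xi$, and let $\mu:\omega\to L_\xi$ be a bijection.
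For $r\in2^\omega$, put
\[\nu_\xi(0)=\top,\qquad\nu_\xi(2j+1)=\mu(j),\qquad
\nu_\xi(2\langle j,i\rangle+2)=\begin{cases}\top&\text{if }r(j)=i,\\\bot&\text{otherwise.}\end{cases}\]
There is a real $d$, definable from $\nu$ and $\mu$, such that the extended hierarchy is good whenever $r\geq_Td$.
Moreover, $r\leq_TT_\xi(x)$ for every $x$.
\end{lem}

\begin{proof}
Any enumeration of $T_\xi(x)$ uniformly computes $r$ and enumerates $E(x)=\{j:x\models\mu(j)\}$.
The \emph{code} of a $\tau_\xi$-open set $U$ is $\{j:[\mu(j)]\subseteq U\}$.
Thus $x\in U$ if and only if $E(x)$ meets this code.

For a finite set $\kappa$ of names of level $<\xi$, a signature $\sigma$, and $\psi\in L_\xi$, let $O(\kappa,\sigma,\psi)$ be the $\tau_\xi$-interior of the set of $y$ with the following property: if $\kappa$ is valid at $y$, then some condition over $y$ with signature $\sigma$ forces $\psi$.
By Lemma \ref{lem:basic}, this does not depend on $r$.

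The bijection $\mu$ provides an enumeration of $\xi$ if $\xi>0$.
Using these enumerations as indices, let $d$ be the join of the following data.
\begin{itemize}
\item The codes of all sets $[\mu(j)]$, $s^{-1}[\mu(j)]$, $[(n,\rho,i)]$, and $\{x:e\in T_\eta(x)'\}$ for $\eta<\xi$, and of their complements. These sets are $\tau_\xi$-clopen by Lemma \ref{lem:def}.
\item The codes of all sets $O(\kappa,\sigma,\psi)$.
\item The operation of conjunction on $\mu$-indices, and the maps $\mu^{-1}\circ\nu_\eta$ for $\eta<\xi$.
\end{itemize}
Let $r\geq_Td$.
The first item gives (H1) and (H2) at $\xi$.
It suffices to check (H3) for atoms.
For triples it follows from (H2), and for $N(\eta,e)$ with $\eta<\xi$ it follows from (H2) and goodness at $\eta$.

It remains to treat $N(\xi,e)$.
Let $p=(t,\bar b,\kappa(y))$ be as in (H3), and let $\kappa_0$ consist of the names in $\kappa$ of level $<\xi$.
We claim that $p\nVdash N(\xi,e)$ if and only if there are $D\in W_e$ and a signature $(t^*,V)$ with $t^*\supseteq t$ such that:
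\begin{enumerate}
\item[(a)] $\kappa(y)\subseteq V$, and each entry $b$ of $\bar b$ satisfies $b\notin V$ and $\ell(t,t^*,b)\subseteq\{0\}$;
\item[(b)] $y\in O(\kappa_0,(t^*,V),\psi)$, where
\[\psi=\nu_\xi(D)\wedge\bigwedge_{(\eta,i)\in\kappa}\nu_\eta\bigl(\ell(t,t^*,\Phi_i(T_\eta(y)))\bigr).\]
\end{enumerate}
Suppose that $q\leq p$ forces $\nu_\xi(D)$, and put $t^*=t_q$.
Then $q\Vdash\psi$.
Lemma \ref{lem:stable}, applied to $q$, $\psi$, and $\kappa_0$, provides $V$ satisfying (a) and (b).
That lemma requires goodness only below $\xi$.

Conversely, (b) gives a condition over $y$ with signature $(t^*,V)$ forcing $\psi$.
By (a), we can add $\bar b$ to its restraints and $\kappa(y)$ to its keys.
The result still forces $\psi$, so it extends $p$ and forces $\nu_\xi(D)$.
This proves the claim.

Since $T_\xi(y)$ uniformly computes $d$, the existence of $D$ and $(t^*,V)$ satisfying (a) and (b) is expressed by a $\Sigma^0_1$ property of $(T_\xi(y),\bar b)$.
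This proves (H3).
\end{proof}

\subsection{A Simultaneous Join}

In this section and the next, fix a good hierarchy whose length $\delta$ is a countable limit ordinal.

A sequence $p_0\geq p_1\geq\cdots$ of conditions over $y$ is \emph{generic} if $z=\bigcup_jt_{p_j}$ is total and the following hold.
\begin{enumerate}
\item[(G1)] For all $\xi<\delta$ and $e$, some $p_j$ forces either $N(\xi,e)$ or $\nu_\xi(D)$ for some $D\in W_e$.
\item[(G2)] Every $a\in2^\omega$ of level $<\delta$ has a finite variant which is a key of some $p_j$.
\item[(G3)] If $a$ is a key of $p_j$ of level $\xi$ and $p_j\Vdash\nu_\xi(i)$, then $z(a\res m)=i$ for some $m\geq|t_{p_j}|$.
\end{enumerate}
We then say that $z$ is \emph{generic over $y$}.
A generic sequence remains generic if we put a weaker condition in front of it.

\begin{lem}\label{lem:generic}
Every condition begins a generic sequence.
If $(p_j)$ is a generic sequence over $y$ producing $z$, then:
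\begin{enumerate}
\item $(z,y)\models\varphi$ if and only if some $p_j$ forces $\varphi$;
\item $T_\xi(z,y)\leq_Ta\oplus z$ for every real $a$ of level $\xi<\delta$ over $y$.
\end{enumerate}
\end{lem}

\begin{proof}
There are countably many tasks, and we show that each can be met by an extension.
Stems can always be lengthened by zeros.
Lemma \ref{lem:decide} handles (G1).
For (G2), add as a key any finite variant that is not yet a restraint.

For (G3), suppose that $q\Vdash\nu_\xi(i)$ and that $a\in K_q$ has level $\xi$.
Take $m\geq|t_q|$ such that no other key or restraint of $q$ extends $a\res m$.
Extend the stem to height $m+1$ by putting $i$ at $a\res m$ and $0$ at the other new nodes, and call the result $q^*$.
Then $q^*\res\xi\leq q\res\xi$, so $q^*\Vdash\nu_\xi(i)$.
Hence $q^*\leq q$.

Item (1) is proved by induction, and only $N(\xi,e)$ needs attention.
By the definition of forcing, the sequence cannot force both $N(\xi,e)$ and some $\nu_\xi(D)$ with $D\in W_e$.
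By (G1), it forces one of them.
The induction hypothesis for $L_\xi$ gives the assertion.

For (2), by (G2) we may replace $a$ by a Turing equivalent key of some $p_j$.
Consider $\{z(a\res m):m\geq|t_{p_j}|\}$.
By (1) and the definition of $\leq$, this set is contained in $T_\xi(z,y)$.
By (1) and (G3), it contains $T_\xi(z,y)$.
So $a\oplus z$ enumerates $T_\xi(z,y)$, and computes it by (H1).
\end{proof}

For $B\subseteq X$, put
\[\Dm B=\{y:(z,y)\in B\text{ for some $z$ generic over }y\}.\]
For a signature $\sigma$, let $\Dm_\sigma B$ be the set of $y$ over which there is a condition $p$ with signature $\sigma$ such that every generic sequence beginning with $p$ produces a $z$ with $(z,y)\in B$.
These operators are monotone, and $\Dm$ commutes with unions.
Moreover,
\begin{equation}\label{eq:ops}
\Dm_\sigma B\subseteq\Dm B\subseteq s[B],\qquad\Dm s^{-1}[B]=B,\qquad\Dm_\sigma B\cap\Dm_\sigma C=\Dm_\sigma(B\cap C).
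\end{equation}
The last equation holds because two conditions with signature $\sigma$ have a common extension with signature $\sigma$.
For a finite sequence $\bar\sigma$ of signatures, $\Dm_{\bar\sigma}$ denotes the corresponding composition.
It also commutes with binary intersections.

\begin{lem}\label{lem:open}
Let $\xi\leq\delta$, let $U$ be $\tau_\xi$-open, and let $n\in\omega$.
Every point of $\Dm^nU$ has a $\tau_\xi$-neighborhood contained in $\Dm_{\bar\sigma}U$ for some $\bar\sigma$ of length $n$.
In particular, $\Dm^nU$ is $\tau_\xi$-open.
\end{lem}

\begin{proof}
Let $y\in\Dm U$.
By Lemma \ref{lem:generic}, some condition over $y$ forces a formula $\varphi\in L_\xi$ with $[\varphi]\subseteq U$.
Lemma \ref{lem:stable} with $\kappa=\emptyset$, followed by Lemma \ref{lem:generic}, gives a neighborhood of $y$ inside some $\Dm_\sigma U$.
For the induction step, write $\Dm^nU$ as a union of open sets, each contained in some $\Dm_{\bar\sigma}U$, and apply this argument to each of them.
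\end{proof}

\subsection{An Ill-Founded Iteration}

We want points $x$ such that $s^nx$ behaves as a generic extension of $s^{n+1}x$ for every $n$.
Such an iteration has no first step.
We obtain it by induction on the topologies instead.

\begin{lem}\label{lem:omega}
There is a nonempty $\tau_\delta$-closed set $\Omega\subseteq X$, definable from the hierarchy, such that:
\begin{enumerate}
\item[(I1)] if $y\in\Omega$ and $z$ is generic over $y$, then $(z,y)\in\Omega$;
\item[(I2)] if a $\tau_\delta$-open set $U$ meets $\Omega$, then $\Omega\subseteq\Dm_{\bar\sigma}(U\cap\Omega)$ for some nonempty sequence $\bar\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition (I1) is equivalent to $\Dm(X\setminus\Omega)\subseteq X\setminus\Omega$.
It implies $\Omega\cap\Dm_{\bar\sigma}B\subseteq\Dm_{\bar\sigma}(B\cap\Omega)$.
So, given (I1), it is enough to obtain $\Omega\subseteq\Dm_{\bar\sigma}U$ in (I2).

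For $\xi\leq\delta$, we define a $\tau_\xi$-closed set $\Omega_\xi$ satisfying (I1), and satisfying (I2) for $\tau_\xi$-open sets.
We also ensure that $\Omega_\xi$ is a $\tau_\eta$-dense subset of $\Omega_\eta$ for all $\eta<\xi$.
Then $\Omega=\Omega_\delta$ is as required.

Put $\Omega_0=X$.
A nonempty $\tau_0$-open set contains $\{x:x(j)\supseteq t_j\text{ for all }j\leq n\}$ for some stems $t_0,\dots,t_n$.
Applying $\Dm_{(t_0,\emptyset)},\dots,\Dm_{(t_n,\emptyset)}$ to this set in turn gives $X$.

Suppose that $\Omega_\xi$ is defined and $\xi<\delta$.
Call $B\subseteq X$ \emph{small} if $\Omega_\xi\cap\Dm^nB$ is meager in the Polish space $(\Omega_\xi,\tau_\xi)$ for every $n\geq0$.
The small sets form a $\sigma$-ideal closed under $\Dm$.
Since $\tau_{\xi+1}$ is second countable, there is a largest small $\tau_{\xi+1}$-open set $O$.
Put $\Omega_{\xi+1}=X\setminus O$.

By (I1) at $\xi$, the set $X\setminus\Omega_\xi$ is small, so $\Omega_{\xi+1}\subseteq\Omega_\xi$.
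A $\tau_\xi$-open set meeting $\Omega_\xi$ is not small, so it meets $\Omega_{\xi+1}$.
This gives density.
The set $\Dm O$ is small, and it is $\tau_{\xi+1}$-open by Lemma \ref{lem:open}.
Hence $\Dm O\subseteq O$, which is (I1).

For (I2), let $U$ be a $\tau_{\xi+1}$-open set meeting $\Omega_{\xi+1}$.
Then some $\Dm^nU$ is nonmeager in $(\Omega_\xi,\tau_\xi)$.
By Lemma \ref{lem:open}, there are $\psi\in L_{\xi+1}$ and $\bar\sigma$ such that $[\psi]\subseteq\Dm_{\bar\sigma}U$ and $[\psi]$ is nonmeager in this space.
As $[\psi]$ is $\tau_\xi$-closed, it contains a nonempty set $Y\cap\Omega_\xi$ with $Y\in\tau_\xi$.
By (I2) at $\xi$, there is a nonempty $\bar\sigma^*$ with
\[\Omega_{\xi+1}\subseteq\Omega_\xi\subseteq\Dm_{\bar\sigma^*}(Y\cap\Omega_\xi)\subseteq\Dm_{\bar\sigma^*}\Dm_{\bar\sigma}U.\]

At a limit $\xi$, put $\Omega_\xi=\bigcap_{\eta<\xi}\Omega_\eta$.
Density in $\Omega_\eta$ follows from (C2), applied along a cofinal sequence starting with $\eta$.
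Condition (I1) is preserved by intersections.
Condition (I2) holds because every basic $\tau_\xi$-open set is $\tau_\eta$-open for some $\eta<\xi$.
\end{proof}

From now on, $\Omega$ carries the Polish topology induced by $\tau_\delta$.

\begin{lem}\label{lem:dynamics}
\begin{enumerate}
\item The shift maps $\Omega$ continuously into itself, and preimages of meager sets under this map are meager.
\item If $A\subseteq\Omega$ and $\Omega\cap s^{-1}[A]\subseteq A$, then $A$ is meager or comeager.
\item If $x\in\Omega$ and $a$ has level $\xi<\delta$ over $sx$, then $a\oplus x\equiv_TT_\xi(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Continuity is given by Lemma \ref{lem:def}.
Put $O=X\setminus\Omega$.
If $s^{-1}[O]$ met $\Omega$, then (I2), \eqref{eq:ops}, and (I1) would give $\Omega\subseteq\Dm^{n+1}s^{-1}[O]=\Dm^nO\subseteq O$ for some $n$.
So $s[\Omega]\subseteq\Omega$.

Let $U$ be a $\tau_\delta$-open set meeting $\Omega$.
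The open set $\Dm U$ also meets $\Omega$, since otherwise $\Dm^nU\subseteq O$ for all $n\geq1$, contrary to (I2).
By (I1), $\Omega\cap\Dm U\subseteq s[U\cap\Omega]$.
Thus images of nonempty open subsets of $\Omega$ have nonempty interior.
Hence preimages of dense open sets are dense open.

(2) If $A$ is nonmeager, then by (D1) it is comeager in a nonempty open set $Y\subseteq\Omega$.
By (1), $A$ is comeager in $\Omega\cap s^{-n}[Y]$ for every $n$.
By (I2), each nonempty open subset of $\Omega$ is mapped onto $\Omega$ by some $s^n$.
So the union of the open sets $\Omega\cap s^{-n}[Y]$ is dense.

(3) By (H2), $a\oplus x\leq_TT_\xi(x)$.
For the converse, fix a name $(\xi,e)$ and put
\[B=\{x:(\xi,e)\text{ is valid at $sx$, and }T_\xi(x)\not\leq_T\Phi_e(T_\xi(sx))\oplus x\}.\]
By (H2) and Lemma \ref{lem:def}, membership in $B$ is an arithmetical property of $T_\xi(x)$.
Since $T_{\xi+n}(x)$ uniformly computes $T_\xi(x)^{(n)}$ and $\delta$ is a limit, $B$ is $\tau_\delta$-open.
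By Lemma \ref{lem:generic}, $\Dm B=\emptyset$.
Hence $B\cap\Omega=\emptyset$ by (I2).
\end{proof}

\subsection{Bounding an Arbitrary Function}

A given function is continuous on a comeager subset of $\Omega$, and we would like to insert a code for it into the hierarchy.
However, doing so changes $\Omega$.
We break this circle by using the fact that there are only countably many signatures, whatever the hierarchy is.

\begin{lem}\label{lem:bound}
Let $f:X\to2^\omega$ be any function, and let $c$ be a real.
There are a good hierarchy of countable limit length $\delta$ and an ordinal $\zeta<\delta$ such that $c\leq_TT_0(x)$ for all $x$, and $f(x)\leq_TT_\zeta(x)$ for comeager many $x\in\Omega$.
\end{lem}

\begin{proof}
In this proof, \emph{definable} means ordinal definable from $f$ and $c$.
The word \emph{least} refers to the canonical well-ordering of the definable objects.

Let $\delta$ be the first nonzero ordinal that is not the range of a definable function on $\omega$.
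Every infinite ordinal below $\delta$ has a least definable real code, so $\delta$ is countable by (D2).
It is a limit ordinal.
By combining least surjections, we see that every definable $\omega$-sequence in $\delta$ is bounded.

Let $\mathbb H$ be the set of definable good hierarchies of length $<\delta$.
It is a well-orderable family of subsets of a countable set, so it is countable by (D2).
For $\xi<\delta$, there is a definable bijection $\omega\to L_\xi$.
Lemma \ref{lem:extend} therefore gives the following.
\begin{enumerate}
\item[($*$)] If $h\in\mathbb H$ has length $\xi$ and $r$ is a definable real, then $h$ has an extension in $\mathbb H$ of length $\xi+1$ in which $r\leq_TT_\xi(x)$ for all $x$.
\end{enumerate}
Taking least extensions at successors and unions at limits, we can extend any $h\in\mathbb H$ within $\mathbb H$ to any greater length $<\delta$.

Let $\mathcal H$ be the set of hierarchies of length $\delta$ whose proper initial segments lie in $\mathbb H$.
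All of them are good.
Give $\mathcal H$ the topology generated by the sets $\mathcal H_h=\{\nu\in\mathcal H:\nu\supseteq h\}$ for $h\in\mathbb H$.
A cofinal $\omega$-sequence in $\delta$ identifies $\mathcal H$ with the space of paths through a countable pruned tree.
So $\mathcal H$ is Polish, and every $\mathcal H_h$ is nonempty.
Its topology is definable, although the cofinal sequence is not.

\smallskip
\emph{Step 1: a description of $f$.}
Fix $\nu\in\mathcal H$, and let $\Omega$ be given by Lemma \ref{lem:omega}.
For $k\in\omega$ and a nonempty sequence $\bar\sigma$ of signatures, let $\theta^\nu(k,\bar\sigma)$ be the least pair $(\varphi,i)\in L_\delta\times2$ such that
\[\Omega\subseteq\Dm_{\bar\sigma}([\varphi]\cap\Omega),\quad\text{and}\quad f(x)(k)=i\text{ for comeager many }x\in[\varphi]\cap\Omega.\]
If there is no such pair, let the value be $(\bot,0)$.
We claim that for comeager many $x\in\Omega$, and all $k$ and $i$,
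\begin{equation}\label{eq:read}
f(x)(k)=i\iff(\exists\bar\sigma)(\exists\varphi)\;[\theta^\nu(k,\bar\sigma)=(\varphi,i)\text{ and }x\models\varphi].
\end{equation}
The implication from right to left holds outside countably many meager sets.
For the converse, it suffices to show that for each $k$, the sets $[\varphi]\cap\Omega$ given by the values $\theta^\nu(k,\bar\sigma)$ have dense union.

By (D1), any nonempty open subset of $\Omega$ contains a nonempty set $[\psi]\cap\Omega$ on a comeager part of which $f(x)(k)$ is constant.
By (I2), $\Omega\subseteq\Dm_{\bar\sigma}([\psi]\cap\Omega)$ for some $\bar\sigma$.
So a pair as above exists for $(k,\bar\sigma)$; let $\theta^\nu(k,\bar\sigma)=(\varphi,i)$.
By \eqref{eq:ops},
\[\Omega\subseteq\Dm_{\bar\sigma}([\varphi]\cap[\psi]\cap\Omega).\]
Hence $[\varphi]\cap[\psi]\cap\Omega\neq\emptyset$, which proves the claim.

\smallskip
\emph{Step 2: making the description definable.}
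The domain of $\theta^\nu$ does not depend on $\nu$.
Identify it computably with $\omega$.
By ($*$), there is a least $h_0\in\mathbb H$ of length $1$ in which $c\leq_TT_0(x)$ for all $x$.

Suppose that $h_n$ is given.
The map $\nu\mapsto\theta^\nu(n)$ has countable range.
By (D1), there are $h\supseteq h_n$ in $\mathbb H$ and a value $v$ such that $\theta^\nu(n)=v$ for comeager many $\nu\in\mathcal H_h$.
Let $(h_{n+1},\theta(n))$ be the least such pair $(h,v)$.

The map $\nu\mapsto\theta^\nu$ is definable, and hence so is this whole recursion.
Therefore $h_\omega=\bigcup_nh_n$ is definable and has length $<\delta$, so it belongs to $\mathbb H$.
The sequence $\theta$ is also definable, and $\theta^\nu=\theta$ for comeager many $\nu\in\mathcal H_{h_\omega}$.

\smallskip
\emph{Step 3: inserting the description.}
Since $\theta$ is definable, all formulas occurring in it belong to a single $L_\xi$ with $\xi<\delta$.
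We may take $\xi$ to be at least the length of $h_\omega$.
Extend $h_\omega$ within $\mathbb H$ to length $\xi+1$.
This fixes a definable $\nu_\xi$, so the real
\[r=\{\langle k,i,j\rangle:(\exists\bar\sigma)\;\theta(k,\bar\sigma)=(\nu_\xi(j),i)\}\]
is definable.
By ($*$), there is a further extension $h\in\mathbb H$ in which $r\leq_TT_{\xi+1}(x)$ for all $x$.

As $\mathcal H_h$ is a nonempty open subset of $\mathcal H_{h_\omega}$, it contains some $\nu$ with $\theta^\nu=\theta$.
For this hierarchy, \eqref{eq:read} gives $f(x)\leq_Tr\oplus T_\xi(x)\leq_TT_{\xi+1}(x)$ for comeager many $x\in\Omega$.
\end{proof}

\subsection{Stabilization of Levels}\label{sec:analysis}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Let $f(x)$ be the join, over all $n$ and $e$, of the graphs of the reals $F_n(\Phi_e(x))$, using the empty set when this value is undefined.
Apply Lemma \ref{lem:bound} to $f$ and $c$.
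We will choose $x\in\Omega$ and put $w_\xi=T_\xi(x)$.

First consider any $x\in\Omega$.
By (H2), $T_\eta(x)'\leq_TT_\xi(x)$ for $\eta<\xi$.
A computable real has level $0$, so Lemma \ref{lem:dynamics}(3) gives $x\equiv_TT_0(x)\geq_Tc$.
The real $T_\xi(sx)'$ has level $\xi+1$ over $sx$, so the same lemma gives
\[T_{\xi+1}(x)\equiv_TT_\xi(sx)'\oplus x\leq_TT_\xi(x)'.\]
Thus $T_{\xi+1}(x)\equiv_TT_\xi(x)'$.

For $n\in\omega$ and $\xi<\delta$, put
\[A_{n,\xi}=\{x\in\Omega:F_n(u)\text{ has level $\xi$ over $x$ for some $u\leq_Tx$ in }\dom F_n\}.\]
Suppose that $x\in\Omega$, and that $v$ witnesses $sx\in A_{n,\xi}$.
Then $v\leq_Tx$, and Lemma \ref{lem:dynamics}(3) gives
\begin{equation}\label{eq:exact}
F_n(v)\oplus x\equiv_TT_\xi(x).
\end{equation}
For $\eta<\xi$, we have $x\leq_TT_\eta(x)<_TT_\xi(x)$.
So $F_n(v)$ has level exactly $\xi$ over $x$, and $x\in A_{n,\xi}$.
By Lemma \ref{lem:dynamics}(2), each $A_{n,\xi}$ is therefore meager or comeager.

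By Lemmas \ref{lem:dynamics}(1) and \ref{lem:bound}, we can choose $x\in\Omega$ such that
\begin{itemize}
\item $f(x)$ has level $<\delta$ over $x$;
\item $x$ lies in none of the meager sets $A_{n,\xi}$;
\item $sx$ lies in all of the comeager sets $A_{n,\xi}$.
\end{itemize}
Let $u\leq_Tx$ belong to $\dom F_n$.
Since $F_n(u)\leq_Tf(x)$, it has some level $\xi<\delta$ over $x$.
Then $x\in A_{n,\xi}$, so this set is comeager and contains $sx$.
Now \eqref{eq:exact} provides $v\leq_Tx$ with $F_n(u)\leq_TT_\xi(x)\equiv_TF_n(v)\oplus x$.
\end{proof}

This completes the proofs of Theorems \ref{thm:martin}, \ref{thm:dec}, and \ref{thm:sol}.

\subsection{Join Theorems and Other Degree Structures}\label{sec:more}

In \cite{Kih}, a join theorem yields a decomposition theorem.
Following the converse argument of Lutz \cite{Lutz}, we can now obtain a cone version of the Shore-Slaman theorem for every order-preserving function.
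The additional hypothesis below follows from $\mathsf{AD}^+$ by a theorem of Woodin.

\begin{cor}
Assume also that every relation on the reals with countable sections can be uniformized.
Let $f\geq_M\id$ be order-preserving.
For all $x$ in some cone and all $a\not\leq_Tf(x)$, there is $z\geq_Tx$ with $f(z)'\leq_Ta\oplus z$.
\end{cor}

\begin{proof}
Let $E_x$ be the set of $a\in2^\omega$ such that $f(z)'\not\leq_Ta\oplus z$ for all $z\geq_Tx$.
Given a perfect tree $S$, put $z=x\oplus S$.
The path of $S$ coding $f(z)'$ is not in $E_x$.
So $E_x$ has no perfect subset, and it is countable by (D1).

If the conclusion fails, then by (D3) and uniformization there is a function $F$, defined on a cone, with $F(x)\in E_x$ and $F(x)\not\leq_Tf(x)$.
By Lemma \ref{lem:trans}, $F\nledec f$.
So $f^+\ledec F$ by Theorem \ref{thm:dec}.
Hence, for $z$ in some cone, there is $x\leq_Tz$ with $f(z)'\leq_TF(x)\oplus z$.
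This contradicts $F(x)\in E_x$.
\end{proof}

Let $\preceq$ be a quasi-order on $2^\omega$ which contains $\leq_T$ and in which $x\oplus y$ is a least upper bound of $x$ and $y$.
Examples are arithmetic reducibility, hyperarithmetic reducibility, and relative constructibility.

\begin{cor}
The $\preceq$-preserving functions $f$ with $x\preceq f(x)$ on a cone are prewellordered by the relation ``$f(x)\preceq g(x)$ on a cone''.
For arithmetic reducibility, the successor of $f$ is $x\mapsto f(x)^{(\omega)}$.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:key} to countably many such functions $f_n$.
By (D3), we can choose $c$ so that, above $c$, we have $x\preceq f_n(x)$ and each comparison $f_n(x)\preceq f_m(x)$ has a constant truth value.
Replacing $x$ by a Turing equivalent element of $2^\omega$, we obtain ordinals $\xi_n$ and reals $v_n\leq_Tx$ with
\[f_n(x)\leq_Tw_{\xi_n}\equiv_Tf_n(v_n)\oplus x\preceq f_n(x).\]
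Thus $\xi_n\leq\xi_m$ implies that $f_n$ is below $f_m$ on a cone.
This gives linearity and well-foundedness.

In the arithmetic case, suppose that $f_1$ is strictly above $f_0$.
Then $\xi_1\geq\xi_0+\omega$, so $w_{\xi_1}$ computes every finite jump of $f_0(x)$.
By the theorem of Enderton and Putnam \cite{EP}, the double jump of any such real computes $f_0(x)^{(\omega)}$.
Hence $f_0(x)^{(\omega)}$ is arithmetic in $f_1(x)$ for cofinally many $x$, and therefore on a cone.
\end{proof}

\subsection{Open Questions}

Our proof orders the functions without describing them.
In particular, it does not settle the order-preserving case of Steel's conjecture on uniformity \cite{St}.

\begin{prob}
Is every order-preserving $f\geq_M\id$ Turing equivalent, on a cone, to a jump operator?
\end{prob}

The reduction in Theorem \ref{thm:sol} may consult the original input, whereas the classical Solecki dichotomy provides a topological embedding.

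\begin{prob}
If $J$ is a jump operator and $F\nledec J$, are there partial continuous functions $h,k$ with $J'=k\circ F\circ h$?
\end{prob}

Finally, by Theorem \ref{thm:martin}, a positive answer to the following question would give the whole of part (2) of Martin's conjecture.

\begin{prob}
Is every invariant $f\geq_M\id$ order-preserving on a cone?
\end{prob}

\end{document}
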